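\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\data}{\mathbf{data}}

\begin{document}

\title{Regularity for free phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that local minimizers of the $(p,q)$-transmission functional
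\[
v\mapsto \int_\Omega \left(|Dv^+|^p+|Dv^-|^q\right)dx
\]
are locally Lipschitz continuous, in every dimension and for all $1<p,q<\infty$. This regularity is optimal. The gradient is H\"older continuous up to the free boundary in each phase, and the free boundary is a $C^{1,\alpha}$ hypersurface near each of its non-critical points.

These facts follow from a regularity theory for the integrals
\[
v\mapsto\int_\Omega \Psi(v,|Dv|)\,dx,
\]
where the Young function $\Psi(y,\cdot)$ depends only measurably on $y$. No gap condition is imposed. We show that the gradient, measured on each level set in units of the energy, is H\"older continuous, with constants depending only on the dimension and the indices of $\Psi$. The Lipschitz estimate persists when a bounded lower semicontinuous potential is added.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the regularity of minimizers of energies whose growth is selected by the value of the minimizer itself. We study the functional
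\begin{align}\label{P}
W^{1,1}(\Omega)\ni v\mapsto \PP(v,\Omega):=\int_\Omega \Psi(v,|Dv|)\,dx,
\end{align}
where $\Omega\subset\R^n$ is open, $n\geqslant2$, each $\Psi(y,\cdot)$ is a Young function, and the dependence on $y$ is merely measurable. The regions occupied by the different phases are then part of the unknown. Typical examples are the following.
\begin{enumerate}
\item[1.] $(p,q)$-transmission: $\Psi(y,t)=t^p$ for $y>0$ and $\Psi(y,t)=t^q$ for $y\leqslant0$, with $1<p,q<\infty$.
\item[2.] Double phase: $\Psi(y,t)=t^p+a(y)t^q$, with $1<p\leqslant q$ and $a\geqslant 0$ bounded.
\item[3.] Variable exponent: $\Psi(y,t)=t^{p(y)}$, with $1<\inf p\leqslant\sup p<\infty$.
\item[4.] Orlicz multi-phase: $\Psi(y,t)=H_0(t)+\sum_{k=1}^Na_k(y)H_k(t)$, with $a_k\geqslant0$ bounded.
\end{enumerate}

When the phases are prescribed in space, as in Zhikov's integrand $|z|^p+a(x)|z|^q$ \cite{Zh}, regularity depends on a balance between $q-p$ and the continuity of $a(\cdot)$. We refer to \cite{BCM,CM,HO} for regularity results and to \cite{BDS,ELM,HO2} for the Lavrentiev phenomenon. Baasandorj and Byun \cite{BB} treated Orlicz multi-phase integrands $F(x,y,z)$ in a unified way. There $F$ depends continuously on $y$, and its growth in $z$ does not depend on $y$. Two different growth rates separated by a fixed interface were studied by Acerbi and Fusco \cite{AF}.

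Our main motivation is the first example, that is,
\begin{align}\label{pq}
\PP_{p,q}(v,\Omega):=\int_\Omega\left(|Dv^+|^p+|Dv^-|^q\right)dx,\qquad v^\pm:=\max\{\pm v,0\}.
\end{align}
The closest earlier work is that of Colombo, Kim and Shahgholian \cite{CKS}, who introduced this free boundary problem. They proved that minimizers exist and are H\"older continuous, and that the free boundary is of class $C^{1,\alpha}$ almost everywhere with respect to the measure $\Delta_pu^+$. To our knowledge, it has remained open whether minimizers are Lipschitz continuous.

The usual approaches to two-phase problems do not answer this question. The monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF} is tied to the Laplacian. The Lipschitz estimates of \cite{DS,DK} use the fact that the two phases merge into a single equation when the gradient is large; see also \cite{BM} for Orlicz growth under a density assumption. For \eqref{pq} no such simplification occurs. Dividing $u^+$ by $m^{1/p}$ and $u^-$ by $m^{1/q}$ gives another minimizer, so a blow-up returns the original problem.

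We now give our assumptions. The function $\Psi:\R\times[0,\infty)\to[0,\infty)$ is Borel, and for every $y\in\R$ and $t>0$,
\begin{align}\label{sa}
\begin{cases}
\Psi(y,\cdot)\in C^1([0,\infty))\cap C^2((0,\infty)),\quad \Psi(y,0)=\Psi_t(y,0)=0<\Psi_t(y,t),\\[2pt]
p_--1\leqslant \dfrac{t\Psi_{tt}(y,t)}{\Psi_t(y,t)}\leqslant p_+-1,\\[6pt]
L^{-1}\leqslant\Psi_t(y,1)\leqslant L.
\end{cases}
\end{align}
Here $L\geqslant1$ and $1<p_-\leqslant2\leqslant p_+<\infty$. Requiring $2\in[p_-,p_+]$ is no restriction, since the interval can be enlarged. The second line is Lieberman's condition \cite{Li}. We also consider
\begin{align}\label{F}
\F(v,\Omega):=\int_\Omega\left[\Psi(v,|Dv|)+G(v)\right]dx,\qquad G:\R\to[0,\Lambda]\ \text{ lower semicontinuous},
\end{align}
where $\Lambda\geqslant0$. This includes the two-phase Bernoulli potentials $G=\Lambda_+\chi_{(0,\infty)}+\Lambda_-\chi_{(-\infty,0)}$ with $\Lambda_\pm\geqslant0$.

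\begin{defn}
We call $u\in W^{1,1}_{\loc}(\Omega)$ a local minimizer of $\F$ if, for every ball $B\Subset\Omega$, we have $\F(u,B)<\infty$ and $\F(u,B)\leqslant\F(v,B)$ for all $v\in u+W_0^{1,1}(B)$. The case $G\equiv0$ defines local minimizers of $\PP$.
\end{defn}

The gradient of a minimizer is in general discontinuous. The quantity that turns out to be continuous is
\begin{align}\label{W}
W_u:=P(u,|Du|)\frac{Du}{|Du|},\qquad\text{where}\qquad P(y,t):=t\Psi_t(y,t)-\Psi(y,t),
\end{align}
with $W_u:=0$ where $Du=0$. The function $P$ is comparable to $\Psi$. We denote the inverse of $P(y,\cdot)$ by $T(y,\cdot)$, and we set
\[
\data\equiv(n,p_-,p_+).
\]
Our main results are as follows.

\begin{thm}[Maximal regularity]\label{thm:mr}
Let $u$ be a local minimizer of $\PP$ under the assumption \eqref{sa}. There are $\alpha\equiv\alpha(\data)\in(0,1)$ and $c\equiv c(\data)$ such that $W_u\in C^{0,\alpha}_{\loc}(\Omega)\cap W^{1,2}_{\loc}(\Omega)$ and
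\begin{align}\label{mr}
\sup_{B_{R/2}}|W_u|+R^\alpha[W_u]_{0,\alpha;B_{R/2}}+R\left(\fint_{B_{R/2}}|DW_u|^2\,dx\right)^{\frac12}\leqslant c\fint_{B_R}\Psi(u,|Du|)\,dx
\end{align}
for every ball $B_R\Subset\Omega$. Moreover:
\begin{enumerate}
\item[1.] Near each point where $W_u\neq0$, every level set of $u$ is a $C^{1,\alpha}$ hypersurface with normal $W_u/|W_u|$.
\item[2.] If $P$ is continuous on $\R\times[0,\infty)$, then $Du$ is continuous. If $P$ is locally H\"older continuous there, then $Du$ is locally H\"older continuous.
\end{enumerate}
\end{thm}

\begin{thm}[Lipschitz regularity]\label{thm:lip}
Let $u$ be a local minimizer of the functional $\F$ in \eqref{F} under the assumption \eqref{sa}. Then $u\in W^{1,\infty}_{\loc}(\Omega)$, and there is $c\equiv c(\data)$ such that
\begin{align}\label{lip}
\|\Psi(u,|Du|)\|_{L^\infty(B_{R/2})}\leqslant c\fint_{B_R}\Psi(u,|Du|)\,dx+c\Lambda
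\end{align}
for every ball $B_R\Subset\Omega$.
\end{thm}

\begin{thm}[The transmission problem]\label{thm:pq}
Let $1<p,q<\infty$ and let $u$ be a local minimizer of $\PP_{p,q}$. Then $u$ is locally Lipschitz continuous, and
\[
W_u=(p-1)|Du^+|^{p-1}Du^+-(q-1)|Du^-|^{q-1}Du^-\in C^{0,\alpha}_{\loc}(\Omega)
\]
for some $\alpha\equiv\alpha(n,p,q)\in(0,1)$. The restrictions of $Du$ to $\{u>0\}$ and to $\{u<0\}$ extend to locally H\"older continuous maps on $\Omega$. At each point $x_0$ of the free boundary $\Gamma:=\Omega\cap(\partial\{u>0\}\cup\partial\{u<0\})$, one of the following holds.
\begin{enumerate}
\item[1.] $W_u(x_0)\neq0$. Near $x_0$, the set $\Gamma$ is a $C^{1,\alpha}$ hypersurface separating the two phases, and $(p-1)|Du^+|^p=(q-1)|Du^-|^q>0$ at each of its points.
\item[2.] $W_u(x_0)=0$. Near $x_0$, we have $u^+(x)\leqslant C|x-x_0|^{1+\alpha/p}$ and $u^-(x)\leqslant C|x-x_0|^{1+\alpha/q}$.
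\end{enumerate}
\end{thm}

Theorem \ref{thm:mr} applies to the other examples as well. For instance, minimizers of $\int(|Dv|^p+a(v)|Dv|^q)\,dx$ have locally H\"older continuous gradients whenever $a$ is H\"older continuous, however large $q-p$ is. The corresponding statement for $a(x)$ is false \cite{ELM}. We make no claim about the size of the critical set $\{W_u=0\}$.

\begin{rmk}\label{rmk:opt}
Lipschitz continuity cannot be improved. Fix $m>0$ and define $u$ by $\int_0^{u(x)}dy/T(y,m)=x_1$, so that $Du=T(u,m)e_1$ and $W_u=me_1$. By convexity,
\[
\Psi(v,|Dv|)\geqslant\Psi_t(v,T(v,m))D_1v-m,
\]
with equality for $v=u$. The integral of the right-hand side depends only on the boundary values of $v$, so $u$ is a local minimizer of $\PP$. For $\PP_{p,q}$ with $p\neq q$, its gradient jumps across $\{x_1=0\}$ for all but one value of $m$.
\end{rmk}

Let us describe the method. It involves a normalization analogous to one in \cite{BB}. There the integrand is rescaled, at the intrinsic size of the solution, so that it takes the value one at one. After this normalization only its indices matter, and the solution is compared with that of a homogeneous equation, with constants that do not see the phase. In our setting no single rescaling does this, because the phase changes from one level set to the next. We therefore rescale each level separately. For $m>0$, the substitution
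\begin{align}\label{scal}
\bar u=\int_0^u\frac{dy}{T(y,m)},
\end{align}
followed by division of the energy by $m$, gives a functional of the same class with $\bar P(\cdot,1)\equiv1$ and $W_{\bar u}=W_u/m$. Thus $W_u$ is the gradient in these units, for all $m$ at once. The main new point is that, for smooth solutions, $W_u$ satisfies a uniformly elliptic first order system in which no derivative of $\Psi$ with respect to $y$ appears.

Several classical ideas enter as well. Maximum principles for functions such as $P-G$ go back to Payne and Philippin \cite{PP}; see also \cite{CGS,Mo}. We split the Hessian along level sets as in \cite{SZ}, and use a divergence identity of the type exploited in \cite{CMa}. The identity \eqref{jac} below is a form of the equation for quotients of partial derivatives used in \cite{AC}. The distinction between a degenerate and a non-degenerate regime follows Uhlenbeck \cite{Uh}. Lemma \ref{lem:lsc} is a variant of a theorem of De Giorgi, Buttazzo and Dal Maso \cite{DBD}.

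Section \ref{sec:2} collects preliminary material. In Section \ref{sec:3} we approximate a given minimizer by smooth solutions. Section \ref{sec:4} contains the first order system and the basic estimates, and Section \ref{sec:5} the decay estimates. Theorems \ref{thm:lip}, \ref{thm:mr} and \ref{thm:pq} are proved in Sections \ref{sec:6}, \ref{sec:7} and \ref{sec:8}, respectively.

\section{Notations and preliminaries}\label{sec:2}

\subsection{Notations}
The letter $c$ stands for constants not smaller than one that depend only on $\data$, unless stated otherwise. We write $(W)_{B}$ for the mean value of $W$ over a ball $B$, and $[W]_{0,\alpha;B}$ for its H\"older seminorm. For vector fields, $(DW)_{ij}=D_jW_i$ and $(\xi\otimes\zeta)_{ij}=\xi_i\zeta_j$.

\subsection{Young functions depending on the level}
Integrating \eqref{sa} gives $p_-\Psi\leqslant t\Psi_t\leqslant p_+\Psi$. With $p_-':=p_-/(p_--1)$, it follows that
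\begin{align}\label{cmp}
\begin{gathered}
(p_--1)\Psi\leqslant P\leqslant(p_+-1)\Psi,\qquad P\leqslant t\Psi_t\leqslant p_-'P,\\
(p_--1)P\leqslant t^2\Psi_{tt}=tP_t\leqslant(p_+-1)p_-'P.
\end{gathered}
\end{align}
Moreover,
\begin{align}\label{grow}
L^{-1}\min\{t^{p_--1},t^{p_+-1}\}\leqslant\Psi_t(y,t)\leqslant L\max\{t^{p_--1},t^{p_+-1}\},
\end{align}
and hence
\begin{align}\label{coer}
t^{p_-}\leqslant1+p_+L\,\Psi(y,t),\qquad t\leqslant1+L_1P(y,t),\qquad L_1:=\frac{p_+L}{p_--1}.
\end{align}
In particular, $T$ is well defined. For fixed $m>0$, the function $T(\cdot,m)$ lies between two positive constants depending only on $m,p_\pm,L$. The upper constant tends to zero with $m$. Finally, \eqref{cmp} implies
\begin{align}\label{Tlog}
\left|\log\frac{T(y,m)}{T(y,m')}\right|\leqslant\frac1{p_--1}\left|\log\frac m{m'}\right|\qquad(m,m'>0).
\end{align}

We use two standard facts about $v\in W^{1,1}$. First, $Dv=0$ a.e.\ on $v^{-1}(Z)$ whenever $|Z|=0$. Second, $D\int_0^v\beta\,dy=\beta(v)Dv$ for every bounded Borel function $\beta$.

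\begin{lem}\label{lem:weak}
Let $\beta_k,\beta$ be uniformly bounded Borel functions with $\beta_k\to\beta$ a.e.\ in $\R$, and let $v_k\rightharpoonup v$ in $W^{1,p_-}(B_1)$. Then $\beta_k(v_k)Dv_k\rightharpoonup\beta(v)Dv$ in $L^{p_-}(B_1)$.
\end{lem}

\begin{proof}
The primitives of $\beta_k$ are equi-Lipschitz and converge locally uniformly. Hence $\int_0^{v_k}\beta_k\,dy\to\int_0^v\beta\,dy$ in $L^1(B_1)$. The gradients of these functions are bounded in $L^{p_-}(B_1)$, so they converge weakly.
\end{proof}

\subsection{Equations with measurable coefficients}
The next two lemmas are part of the De Giorgi--Nash--Moser theory. See \cite[Chapter 8]{GT} and \cite[Chapter 4]{HL} for the first, and \cite[Chapter 7]{Gi} for the second.

\begin{lem}\label{lem:lin}
Let $\A$ be a measurable field of symmetric matrices with eigenvalues in $[1/c_0,c_0]$. There are $c$ and $\alpha_0\in(0,1)$, depending only on $n$ and $c_0$, with the following properties.
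\begin{enumerate}
\item[1.] If $h\in W^{1,2}(B_r)$ and $\Div(\A Dh)=0$, then $\int_{B_{\theta r}}|Dh|^2\,dx\leqslant c\theta^{n-2+2\alpha_0}\int_{B_r}|Dh|^2\,dx$ for $0<\theta\leqslant1$.
\item[2.] If $0\leqslant h\in W^{1,2}(B_{2r})$ and $-\Div(\A Dh)\geqslant0$, then $(h)_{B_r}\leqslant c\inf_{B_r}h$.
\item[3.] If $h\in W^{1,2}_0(B_r)$ and $-\Div(\A Dh)=f_0+\Div f_1$, then $\|h\|_{L^\infty}\leqslant c\left(r^2\|f_0\|_{L^\infty}+r\|f_1\|_{L^\infty}\right)$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:dg}
Let $0\leqslant z\in W^{1,2}(B_r)$ with $r\leqslant1$, and let $k_0>0$. Suppose that
\[
\int_{B_{r_1}\cap\{z>k\}}|Dz|^2\,dx\leqslant\frac{c_0}{(r_2-r_1)^2}\int_{B_{r_2}}(z-k)_+^2\,dx+c_0k^2|B_{r_2}\cap\{z>k\}|
\]
for all $k\geqslant k_0$ and all concentric balls $B_{r_1}\Subset B_{r_2}\subset B_r$. Then
\[
\sup_{B_{r/2}}z^{1/2}\leqslant c(n,c_0)\left(\fint_{B_r}z^{1/2}\,dx+k_0^{1/2}\right).
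\]
\end{lem}

\section{Approximation of minimizers}\label{sec:3}

In this section $u$ is a local minimizer of $\F$ and $B_1\Subset\Omega$. By \eqref{coer}, $u\in W^{1,p_-}(B_1)$. The functional is not convex, so a regularized Dirichlet problem need not select $u$ in the limit. We correct this by a vanishing penalization.

\begin{defn}
An integrand $\Psi$ satisfying \eqref{sa} is called regular if $(y,z)\mapsto\Psi(y,|z|)$ is smooth and, for some $C>1$,
\[
t\Psi_{tt}=\Psi_t\ \text{ for }t\leqslant1/C,\qquad t\Psi_{tt}=(p_--1)\Psi_t\ \text{ for }t\geqslant C,\qquad|\Psi_{yt}|\leqslant C\Psi_t.
\]
\end{defn}

None of our estimates will depend on this constant $C$.

\begin{lem}\label{lem:reg}
There are regular integrands $\Psi_k$, satisfying \eqref{sa} with the same $p_\pm$ and $L$, and smooth Lipschitz functions $G_k:\R\to[0,\Lambda]$, with the following properties.
\begin{enumerate}
\item[1.] For a.e.\ $y$, $\Psi_k(y,\cdot)\to\Psi(y,\cdot)$ in $C^1([0,j])$ for every $j$.
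\item[2.] $\liminf_kG_k(y_k)\geqslant G(y)$ whenever $y_k\to y$.
\item[3.] The functionals $\F_k(v):=\int_{B_1}[\Psi_k(v,|Dv|)+G_k(v)]\,dx$ satisfy $\limsup_k\F_k(u)\leqslant\F(u,B_1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $b(y):=\Psi_t(y,1)$ and $h:=t\Psi_{tt}/\Psi_t$, so that
\begin{align}\label{rep}
\Psi_t(y,t)=b(y)\exp\int_1^th(y,s)\,\frac{ds}s.
\end{align}
Let $h^k:=h$ for $1/k\leqslant t\leqslant k$, $h^k:=1$ for $t<1/k$, and $h^k:=p_--1$ for $t>k$. Let $\Psi^k$ be obtained from $b$ and $h^k$ through \eqref{rep}, with $\Psi^k(y,0)=0$. Then $\Psi^k_t\leqslant\Psi_t$ for $t\geqslant1/k$, and $\Psi_t^k\leqslant L$ for $t\leqslant1/k$. Thus $\Psi^k\leqslant\Psi+L/k$.

Now mollify $b$ in $y$, and $h^k$ in $(y,\log t)$, at a scale $\delta\leqslant1$. Formula \eqref{rep} gives a regular integrand $\Psi^{k,\delta}$ satisfying \eqref{sa}, with $\Psi^{k,\delta}\leqslant C_k(1+t^{p_-})$ uniformly in $\delta$. Along a sequence $\delta\to0$, we have $\Psi^{k,\delta}(y,\cdot)\to\Psi^k(y,\cdot)$ for a.e.\ $y$. Since $Du=0$ a.e.\ on the preimage of a null set, dominated convergence gives
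\[
\int_{B_1}\Psi^{k,\delta}(u,|Du|)\,dx\to\int_{B_1}\Psi^k(u,|Du|)\,dx.
\]
Choose $\delta_k$ so that these integrals differ by at most $1/k$, and so small that the mollified functions converge to $b$ and $h$ in $L^1_{\loc}$ as $k\to\infty$. Set $\Psi_k:=\Psi^{k,\delta_k}$. Along a subsequence, the first assertion follows from \eqref{rep} and \eqref{grow}.

The functions $G^k(y):=\inf_{y'}\{G(y')+k|y-y'|\}$ are $k$-Lipschitz and increase to $G$. Let $G_k$ be the mollification of $G^k$ at the scale $k^{-2}$. Then $G^j-1/k\leqslant G_k\leqslant G+1/k$ for $j\leqslant k$. The other two assertions follow.
\end{proof}

\begin{lem}\label{lem:lsc}
If $v_k\rightharpoonup v$ in $W^{1,p_-}(B_1)$, then $\F(v,B_1)\leqslant\liminf_k\F_k(v_k)$. The same holds along any subsequence.
\end{lem}

\begin{proof}
We may assume that $v_k\to v$ a.e. The term containing $G_k$ is handled by Fatou's lemma.

By Egorov's theorem, there are increasing compact sets $K_j\subset\R$, whose union has full measure, such that $\Psi_k\to\Psi$ and $\partial_t\Psi_k\to\Psi_t$ locally uniformly on $K_j\times[0,\infty)$. In particular, $\Psi$ and $\Psi_t$ are continuous on this set. Fix $j$ and put
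\[
E_j:=\{v\in K_j,\ |Dv|\leqslant j\},\qquad Z_k:=\chi_{K_j}(v_k)Dv_k.
\]
Let $y_k(x)$ be the smallest of the points of $K_j$ nearest to $v_k(x)$. On $E_j$ we have $y_k\to v$ a.e., and $Z_k\rightharpoonup Dv$ by Lemma \ref{lem:weak}. Since $Z_k=0$ where $v_k\notin K_j$, convexity gives
\[
\Psi_k(v_k,|Dv_k|)\geqslant\Psi_k(y_k,|Z_k|)\geqslant\Psi_k(y_k,|Dv|)+\partial_t\Psi_k(y_k,|Dv|)\frac{Dv}{|Dv|}\cdot(Z_k-Dv),
\]
where the last term is zero if $Dv=0$. On $E_j$, the functions $\Psi_k(y_k,|Dv|)$ and $\partial_t\Psi_k(y_k,|Dv|)$ are uniformly bounded and converge a.e. Therefore
\[
\liminf_k\int_{B_1}\Psi_k(v_k,|Dv_k|)\,dx\geqslant\int_{E_j}\Psi(v,|Dv|)\,dx.
\]
The sets $E_j$ increase and cover almost all of $\{Dv\neq0\}$, so it remains to let $j\to\infty$.
\end{proof}

\begin{lem}\label{lem:sel}
There are positive numbers $\eps_k\to0$ and functions $v_k,f_k\in C^\infty(B_1)$ such that
\begin{align}\label{sel}
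v_k\rightharpoonup u\ \text{ in }W^{1,p_-}(B_1),\qquad\limsup_k\F_k(v_k)\leqslant\F(u,B_1),\qquad|f_k|\leqslant\eps_k,
\end{align}
and
\begin{align}\label{ELk}
\Div\left(\partial_t\Psi_k(v_k,|Dv_k|)\frac{Dv_k}{|Dv_k|}\right)=\partial_y\Psi_k(v_k,|Dv_k|)+G_k'(v_k)+f_k\qquad\text{in }B_1.
\end{align}
\end{lem}

\begin{proof}
Let $X:=u+W_0^{1,p_-}(B_1)$. By \eqref{coer}, minimizers of $\F_k$ in $X$ exist and are bounded in $W^{1,p_-}(B_1)$. Lemma \ref{lem:lsc} and the minimality of $u$ give $\liminf_k\min_X\F_k\geqslant\F(u,B_1)$. By Lemma \ref{lem:reg}, it follows that
\[
0\leqslant d_k:=\F_k(u)-\min_X\F_k\to0.
\]
Set $\eps_k:=(d_k+1/k)^{1/2}$ and $\vartheta(y):=\sqrt{1+y^2}-1$. Take $u_k\in C_0^\infty(B_1)$ with $\|u_k-u\|_{L^1(B_1)}\leqslant1/k$. Let $v_k$ minimize
\[
X\ni v\mapsto\F_k(v)+\eps_k\int_{B_1}\vartheta(v-u_k)\,dx.
\]
Comparison with $u$ gives
\[
\F_k(v_k)\leqslant\F_k(u)+\frac{\eps_k}k,\qquad\int_{B_1}\vartheta(v_k-u_k)\,dx\leqslant\frac{d_k}{\eps_k}+\frac1k\to0.
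\]
Thus \eqref{sel} holds with $f_k:=\eps_k\vartheta'(v_k-u_k)$, and \eqref{ELk} is the Euler--Lagrange equation.

For fixed $k$ the integrand has standard $p_-$-growth, so $v_k$ is locally bounded \cite[Chapter 7]{Gi}. The equation has smooth coefficients, ellipticity comparable to $(1+|z|)^{p_--2}$, and a right-hand side bounded by $C_k(1+|z|)^{p_-}$. Bounded weak solutions of such equations have locally H\"older continuous gradients \cite{To}. Since the equation is non-degenerate, Schauder theory gives $v_k\in C^\infty(B_1)$.
\end{proof}

\section{Basic regularity results}\label{sec:4}

In this section and the next, $\Psi$ is a regular integrand, $G:\R\to[0,\Lambda]$ is smooth, and $v,f\in C^\infty(B_1)$ satisfy
\begin{align}\label{EL}
\Div\left(\Psi_t(v,|Dv|)\frac{Dv}{|Dv|}\right)=\Psi_y(v,|Dv|)+G'(v)+f,\qquad|f|\leqslant\eps,\qquad0<\eps\leqslant\frac1{4L_1}.
\end{align}
We abbreviate
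\[
t:=|Dv|,\qquad\rho:=P(v,t)-G(v),\qquad g:=tf,\qquad U:=\{\rho>\Lambda\},
\]
and we evaluate $\Psi$, $P$ and their derivatives at $(v,t)$.

\subsection{A first order system}
On the open set $U$ we have $t>0$ and $\rho\leqslant P\leqslant2\rho$. There we define
\[
\nu:=\frac{Dv}t,\qquad\Pi:=I-\nu\otimes\nu,\qquad W:=\rho\nu,\qquad\lambda_1:=\frac{t\Psi_t}\rho,\qquad\lambda_2:=\frac{t^2\Psi_{tt}}\rho.
\]
By \eqref{cmp},
\begin{align}\label{lam}
1\leqslant\lambda_1\leqslant2p_-',\qquad p_--1\leqslant\lambda_2\leqslant2(p_+-1)p_-'.
\end{align}
Hence the eigenvalues of the symmetric matrices
\[
\A:=\lambda_1^{-1}\nu\otimes\nu+\lambda_2^{-1}\Pi,\qquad\B:=\lambda_2\,\nu\otimes\nu+\lambda_1\Pi
\]
lie in $[1/c,c]$.

For a square matrix $M$, let $\N(M):=\tr(M^2)-(\tr M)^2$. For every $C^1$ vector field $W$ and every $\xi\in\R^n$, we have
\begin{align}\label{null}
\N(DW)=\Div\big[(DW)(W-\xi)-(\Div W)(W-\xi)\big]
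\end{align}
in the sense of distributions. This is a direct computation for smooth fields, and it extends to $C^1$ fields by mollification.

\begin{lem}\label{lem:sys}
At every point of $U$,
\begin{align}
|DW|&\leqslant c|\Pi\,DW|+|g|,\label{s1}\\
\N(DW)&\geqslant c^{-1}|DW|^2-2g^2,\label{s2}\\
(DW)W-(\Div W)W&=\tfrac12\A D(\rho^2)-\lambda_1^{-1}gW.\label{s3}
\end{align}
\end{lem}

\begin{proof}
Since $D\nu=\Pi D^2v/t$, we can write
\[
D\nu=S+\kappa\otimes\nu,\qquad S:=\frac{\Pi\,D^2v\,\Pi}t,\qquad\kappa:=\frac{\Pi\,Dt}t.
\]
The matrix $S$ is symmetric, and $H:=\tr S=\Div\nu$. Equation \eqref{EL} reads
\[
\Psi_{tt}\,\nu\cdot Dt+t\Psi_{yt}+\Psi_tH=\Psi_y+G'+f.
\]
On the other hand,
\[
D\rho=t\Psi_{tt}Dt+t\left(t\Psi_{yt}-\Psi_y-G'\right)\nu.
\]
We eliminate $t\Psi_{yt}-\Psi_y-G'$ between these two equations. All derivatives with respect to $y$ disappear, and we obtain
\begin{align}\label{key}
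D\rho=\lambda_2\rho\,\kappa+(g-\lambda_1\rho H)\,\nu.
\end{align}
Consequently, with respect to the splitting $\R^n=\nu^\perp\oplus\R\nu$,
\[
DW=\rho\,D\nu+\nu\otimes D\rho=\begin{pmatrix}\rho S&\rho\kappa\\ \lambda_2\rho\kappa^{\mathsf T}&g-\lambda_1\rho H\end{pmatrix}.
\]
The first block row is $\Pi\,DW$, and \eqref{s1} follows. Next,
\[
\N(DW)=\rho^2|S|^2+2\lambda_2\rho^2|\kappa|^2+(2\lambda_1-1)\rho^2H^2-2g\rho H.
\]
Since $\lambda_1\geqslant1$, the sum of the last two terms is at least $-g^2$. Hence $\N(DW)\geqslant c^{-1}|\Pi\,DW|^2-g^2$, and \eqref{s1} gives \eqref{s2}. Finally, the left-hand side of \eqref{s3} equals $\rho^2(\kappa-H\nu)$, while \eqref{key} gives $\A D\rho=\rho(\kappa-H\nu)+\lambda_1^{-1}g\nu$. This proves \eqref{s3}.
\end{proof}

\subsection{Local boundedness of the energy density}

\begin{lem}\label{lem:sup}
For every ball $B_r\Subset B_1$,
\begin{align}\label{sup}
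\sup_{B_{r/2}}P(v,|Dv|)\leqslant c\fint_{B_r}P(v,|Dv|)\,dx+c(\Lambda+\eps).
\end{align}
\end{lem}

\begin{proof}
Let $z:=\rho_+^2$ and $k\geqslant k_0:=(\Lambda+2\eps)^2$. On $\{z>k\}$, \eqref{coer} gives
\[
|g|\leqslant\eps(1+2L_1\rho)\leqslant\rho.
\]
For $\eta\in C_0^\infty(B_r)$, the Lipschitz function $\varphi:=\eta^2(z-k)_+$ has compact support in $U$. We test \eqref{null}, with $\xi=0$, against $\varphi$. By \eqref{s2} and \eqref{s3},
\[
\frac12\int\A Dz\cdot D\varphi\,dx\leqslant\int\left(|g|\rho|D\varphi|+2g^2\varphi\right)dx\leqslant\int z\left(|D\varphi|+2\varphi\right)dx.
\]
Young's inequality then yields
\[
\int_{\{z>k\}}\eta^2|Dz|^2\,dx\leqslant c\int_{\{z>k\}}\left[(z-k)^2\left(|D\eta|^2+\eta^2\right)+k^2\eta^2\right]dx.
\]
Thus Lemma \ref{lem:dg} applies to $z$. Since $\rho_+\leqslant P\leqslant\rho_++\Lambda$, we arrive at \eqref{sup}.
\end{proof}

\subsection{Caccioppoli inequality and higher integrability}\label{sec:4.3}
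From here to the end of Section \ref{sec:5} we take $G\equiv0$ and $\Lambda=0$. Then $U=\{Dv\neq0\}$ and $W=W_v$. Where $|Dv|$ is small, $W$ is a smooth function of $v$ times $|Dv|Dv$. Hence $W\in C^1(B_1)$, and $W$, $DW$ and $g$ vanish outside $U$. Setting $\nu:=e_1$ and $\lambda_1=\lambda_2:=1$ outside $U$, we see that Lemma \ref{lem:sys} holds in all of $B_1$.

We fix a ball $B_{2r}\Subset B_1$ and numbers $M,\gamma$ such that
\begin{align}\label{Mg}
|W|\leqslant M\quad\text{and}\quad|g|\leqslant\gamma\qquad\text{in }B_{2r}.
\end{align}
For concentric balls $B_s$, we write
\[
E(s):=\fint_{B_s}|W-(W)_{B_s}|^2\,dx,\qquad\mu(s):=\sup_{B_s}|W|^2.
\]

\begin{lem}\label{lem:cacc}
There is $\delta\equiv\delta(\data)>0$ such that
\begin{align}\label{hi}
\fint_{B_{r/2}}|DW|^2\,dx+\left(\fint_{B_{r/4}}|DW|^{2(1+\delta)}\,dx\right)^{\frac1{1+\delta}}\leqslant c\left(\frac{E(r)}{r^2}+\gamma^2\right).
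\end{align}
\end{lem}

\begin{proof}
Let $B_s(x)\subset B_r$, and let $\eta\in C_0^\infty(B_s(x))$ satisfy $0\leqslant\eta\leqslant1$, $\eta=1$ on $B_{s/2}(x)$ and $|D\eta|\leqslant4/s$. Testing \eqref{null} against $\eta^2$, and using \eqref{s2} and Young's inequality, we find
\[
\fint_{B_{s/2}(x)}|DW|^2\,dx\leqslant\frac c{s^2}\fint_{B_s(x)}|W-\xi|^2\,dx+c\gamma^2
\]
for every $\xi\in\R^n$. This bounds the first term in \eqref{hi}. Together with the Sobolev--Poincar\'e inequality, it is also a reverse H\"older inequality for $|DW|^2+\gamma^2$ on all such balls. Gehring's lemma \cite[Theorem 6.6]{Gi} then bounds the second term by $c\fint_{B_{r/2}}(|DW|^2+\gamma^2)\,dx$.
\end{proof}

\section{Harmonic type approximation and decay estimates}\label{sec:5}

We keep the setting of Section \ref{sec:4.3}. The integrand cannot be frozen in $y$. The comparison equation will instead be linear, with measurable coefficients. It comes from the following identity.

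\begin{lem}\label{lem:jac}
For all $i,j\in\{1,\dots,n\}$,
\begin{align}\label{jac}
\Div\big[\B(\nu_jDW_i-\nu_iDW_j)\big]=D_i(g\nu_j)-D_j(g\nu_i)\qquad\text{in }B_1.
\end{align}
\end{lem}

\begin{proof}
Write $F(y,z):=\Psi(y,|z|)$ and $v_i:=D_iv$. The field $\Sigma:=D_zF(v,Dv)$ is smooth and satisfies
\[
\Div\Sigma=F_y+f,\qquad D_i\Sigma=D_z^2F\,Dv_i+v_iD_zF_y.
\]
Let $X:=v_jD_i\Sigma-v_iD_j\Sigma$. By the symmetry of $D_z^2F$,
\[
Dv_j\cdot D_i\Sigma-Dv_i\cdot D_j\Sigma=D_zF_y\cdot(v_iDv_j-v_jDv_i).
\]
By the chain rule,
\[
v_jD_i[F_y(v,Dv)]-v_iD_j[F_y(v,Dv)]=D_zF_y\cdot(v_jDv_i-v_iDv_j).
\]
These two expressions cancel in $\Div X$, and therefore
\[
\Div X=v_jD_if-v_iD_jf=D_i(fv_j)-D_j(fv_i).
\]
This is the right-hand side of \eqref{jac}. On $U$ we have $t^2D_z^2F=\rho\B$, so that
\[
X=D_z^2F\,(v_jDv_i-v_iDv_j)=\rho\,\B(\nu_jD\nu_i-\nu_iD\nu_j)=\B(\nu_jDW_i-\nu_iDW_j).
\]
Outside $U$, both $X$ and $DW$ vanish.
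\end{proof}

\begin{lem}[The non-degenerate regime]\label{lem:nd}
There are $\theta\in(0,1/8)$ and $\eps_0\in(0,1)$, depending only on $\data$, such that
\begin{align}\label{nd}
E(r)\leqslant\eps_0|(W)_{B_r}|^2\qquad\Longrightarrow\qquad E(\theta r)\leqslant\tfrac12E(r)+c\gamma^2.
\end{align}
\end{lem}

\begin{proof}
If $\xi:=(W)_{B_r}$ vanishes, then $W\equiv0$ in $B_r$ and there is nothing to prove. Otherwise we rotate the coordinates so that $\xi=|\xi|e_n$. We write $W':=(W_1,\dots,W_{n-1})$ and
\[
\mathcal R:=|\nu-e_n|\,|DW|+|g|,\qquad J:=r^{-2}E(r)+\gamma^2.
\]

\textbf{Step 1: Smallness of the error.} We have $|\nu-e_n|\leqslant2\min\{1,|W-\xi|/|\xi|\}$. Hence
\[
\fint_{B_{r/4}}|\nu-e_n|^{\frac{2(1+\delta)}\delta}\,dx\leqslant c\,\frac{E(r)}{|\xi|^2}\leqslant c\eps_0.
\]
H\"older's inequality and \eqref{hi} give
\begin{align}\label{err}
\fint_{B_{r/4}}\mathcal R^2\,dx\leqslant c\eps_0^{\frac\delta{1+\delta}}J+c\gamma^2.
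\end{align}

\textbf{Step 2: Comparison.} Let $i<n$. By \eqref{jac} with $j=n$, we have $\Div(\B DW_i)=\Div Y_i$, where
\[
Y_i:=\B\big[(1-\nu_n)DW_i+\nu_iDW_n\big]+g\nu_ne_i-g\nu_ie_n,\qquad|Y_i|\leqslant c\mathcal R.
\]
Let $h_i\in W_i+W_0^{1,2}(B_{r/4})$ solve $\Div(\B Dh_i)=0$. Energy estimates give
\[
\int_{B_{r/4}}|DW_i-Dh_i|^2\,dx\leqslant c\int_{B_{r/4}}\mathcal R^2\,dx,\qquad\int_{B_{r/4}}|Dh_i|^2\,dx\leqslant c\int_{B_{r/4}}|DW_i|^2\,dx.
\]
By the first part of Lemma \ref{lem:lin} and \eqref{hi}, for any $\theta\in(0,1/8)$,
\begin{align}\label{tan}
\fint_{B_{\theta r}}|DW'|^2\,dx\leqslant c\theta^{2\alpha_0-2}J+c\theta^{-n}\fint_{B_{r/4}}\mathcal R^2\,dx.
\end{align}

\textbf{Step 3: The full gradient.} The projection $\Pi$ differs from $I-e_n\otimes e_n$ by at most $c|\nu-e_n|$. Thus \eqref{s1} implies $|DW|\leqslant c|DW'|+c\mathcal R$, and \eqref{tan} also holds with $DW$ in place of $DW'$. By Poincar\'e's inequality, \eqref{err} and $r\leqslant1$,
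\[
E(\theta r)\leqslant c\left(\theta^{2\alpha_0}+\theta^{2-n}\eps_0^{\frac\delta{1+\delta}}\right)E(r)+c\theta^{2-n}\gamma^2.
\]
We choose first $\theta$ and then $\eps_0$ small enough to obtain \eqref{nd}.
\end{proof}

\begin{lem}[The degenerate regime]\label{lem:deg}
Let $\eps_0$ be as in Lemma \ref{lem:nd}. There is $\sigma\equiv\sigma(\data)\in(0,1)$ such that
\begin{align}\label{deg}
E(r)>\eps_0|(W)_{B_r}|^2\qquad\Longrightarrow\qquad\mu(r/2)\leqslant\sigma\mu(2r)+c\left(\gamma^2+\gamma M+\eps^2\right).
\end{align}
\end{lem}

\begin{proof}
\textbf{Step 1: The energy is controlled by the decay of the supremum.} Let $z:=\mu(2r)-|W|^2$, which is non-negative in $B_{2r}$. By \eqref{null}, \eqref{s2} and \eqref{s3},
\[
-\Div(\A Dz)\geqslant c_1^{-1}|DW|^2-4g^2+\Div\left(2\lambda_1^{-1}gW\right)
\]
for some $c_1\equiv c_1(\data)$. Let $z_1,z_2,\psi\in W_0^{1,2}(B_{2r})$ solve
\[
-\Div(\A Dz_1)=c_1^{-1}|DW|^2,\quad-\Div(\A Dz_2)=-4g^2+\Div\left(2\lambda_1^{-1}gW\right),\quad-\Div(\A D\psi)=\chi_{B_r}.
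\]
The maximum principle gives $z\geqslant z_1+z_2$, $z_1\geqslant0$ and $\psi\geqslant0$. The third part of Lemma \ref{lem:lin} gives $|z_2|\leqslant c(\gamma^2+\gamma M)$.

We test the equation for $\psi$ against $\psi$, and against a cut-off function $\eta\in C_0^\infty(B_{2r})$ with $\eta=1$ on $B_r$ and $|D\eta|\leqslant2/r$. By the Cauchy--Schwarz inequality,
\[
\int_{B_r}\psi\,dx=\int\A D\psi\cdot D\psi\,dx\geqslant\frac{|B_r|^2}{\int\A D\eta\cdot D\eta\,dx}\geqslant\frac{r^{n+2}}c.
\]
The second part of Lemma \ref{lem:lin} now gives $\psi\geqslant r^2/c$ in $B_r$. Applying it also to $z_1$, and using the symmetry of $\A$, we get
\[
c\inf_{B_r}z_1\geqslant\fint_{B_r}z_1\,dx=\frac1{c_1|B_r|}\int_{B_{2r}}|DW|^2\psi\,dx\geqslant\frac{r^2}c\fint_{B_r}|DW|^2\,dx.
\]
Since $\inf_{B_r}z=\mu(2r)-\mu(r)$, Poincar\'e's inequality yields
\begin{align}\label{drop}
E(r)\leqslant c\left[\mu(2r)-\mu(r)\right]+c\left(\gamma^2+\gamma M\right).
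\end{align}

\textbf{Step 2: Conclusion.} The assumption in \eqref{deg} implies $\fint_{B_r}|W|^2\,dx\leqslant(1+\eps_0^{-1})E(r)$. By Lemma \ref{lem:sup}, \eqref{drop} and the monotonicity of $\mu$,
\[
\mu(r/2)\leqslant cE(r)+c\eps^2\leqslant c_2\left[\mu(2r)-\mu(r/2)\right]+c\left(\gamma^2+\gamma M+\eps^2\right)
\]
for some $c_2\equiv c_2(\data)$. This is \eqref{deg} with $\sigma:=c_2/(1+c_2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:lip}}\label{sec:6}

The function $u(x_0+Rx)/R$ is a local minimizer of the functional with integrand $\Psi(Ry,t)+G(Ry)$, which satisfies the same assumptions. We may therefore take $B_R=B_1$.

Let $v_k$ be given by Lemma \ref{lem:sel}, and let $P_k$ and $T_k$ be associated with $\Psi_k$. For large $k$, equation \eqref{ELk} is of the form \eqref{EL}. We apply Lemma \ref{lem:sup} on balls of radius $1/8$ centered in $B_{3/4}$. By \eqref{cmp} and \eqref{sel},
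\begin{align}\label{supk}
\limsup_{k\to\infty}\,\sup_{B_{3/4}}P_k(v_k,|Dv_k|)\leqslant m_0:=c\fint_{B_1}\Psi(u,|Du|)\,dx+c\Lambda.
\end{align}

We pass to the limit by means of the substitution \eqref{scal}. For every $m>0$, the functions $1/T_k(\cdot,m)$ are uniformly bounded. By Lemma \ref{lem:reg}, they converge a.e.\ to $1/T(\cdot,m)$. Lemma \ref{lem:weak} thus gives
\begin{align}\label{wl}
\frac{Dv_k}{T_k(v_k,m)}\rightharpoonup\frac{Du}{T(u,m)}\qquad\text{in }L^{p_-}(B_1).
\end{align}
If $m>m_0$, the left-hand side has modulus at most one in $B_{3/4}$ for large $k$. The same is then true of the limit, that is, $P(u,|Du|)\leqslant m$ a.e.\ in $B_{3/4}$. Letting $m\downarrow m_0$ and using \eqref{cmp}, we obtain \eqref{lip}. The local boundedness of $Du$ follows from \eqref{coer}. \qed

\section{Proof of Theorem \ref{thm:mr}}\label{sec:7}

We take $B_R=B_1$ as before, now with $G_k\equiv0$ and $\Lambda=0$. We may assume that $\PP(u,B_1)>0$. Let
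\[
W^k:=P_k(v_k,|Dv_k|)\frac{Dv_k}{|Dv_k|},\qquad M:=2m_0=c\fint_{B_1}\Psi(u,|Du|)\,dx.
\]
By \eqref{supk} and \eqref{coer}, for large $k$ the bounds \eqref{Mg} hold for $W^k$ throughout $B_{3/4}$, with
\[
\gamma=\gamma_k:=\eps_k(1+L_1M)\to0.
\]
Lemma \ref{lem:cacc} and a covering argument give $\limsup_k\|DW^k\|_{L^2(B_{5/8})}\leqslant cM$. Along a subsequence, $W^k$ converges to some $W$ in $L^2(B_{5/8})$ and a.e., and
\begin{align}\label{lim}
\|W\|_{L^\infty(B_{5/8})}+\|DW\|_{L^2(B_{5/8})}\leqslant cM.
\end{align}

\textbf{Step 1: Identification of the limit.} For rational $m>0$ and $\tau\in(0,1)$, let $A_{m,\tau}$ be the set of points of $B_{5/8}$ where $W\neq0$ and $|\log(|W|/m)|<\tau$. Where $W^k\neq0$,
\[
\frac{Dv_k}{T_k(v_k,m)}=\frac{T_k(v_k,|W^k|)}{T_k(v_k,m)}\,\frac{W^k}{|W^k|}.
\]
These fields are uniformly bounded in $B_{5/8}$. By \eqref{Tlog}, at a.e.\ point of $A_{m,\tau}$ they are eventually within $c\tau$ of $W/|W|$. Hence \eqref{wl} implies
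\[
\left|\frac{Du}{T(u,m)}-\frac W{|W|}\right|\leqslant c\tau\qquad\text{a.e.\ in }A_{m,\tau}.
\]
At a.e.\ point $x$ with $W(x)\neq0$, we let $m\to|W(x)|$ and $\tau\to0$ through rational values. This gives
\begin{align}\label{inv}
Du=T(u,|W|)\frac W{|W|}.
\end{align}
On $\{W=0\}$ we have $Dv_k\to0$ boundedly a.e., so $Du=0$ a.e.\ there. Thus $W=W_u$ a.e.\ in $B_{5/8}$.

\textbf{Step 2: Iteration.} Fix $x_0\in B_{1/2}$ and put $r_j:=\theta^j/16$. Let $E_j:=E(r_j)$ and $\mu_j:=\mu(2r_j)$ be computed for $W^k$ on balls centered at $x_0$. For every $j$,
\[
E_j\leqslant\mu_j\leqslant M^2,\qquad E_{j+1}\leqslant\theta^{-n}E_j,\qquad\mu_{j+1}\leqslant\mu_j.
\]
Since $2r_{j+1}\leqslant r_j/2$, Lemmas \ref{lem:nd} and \ref{lem:deg} show that, for every $j$,
\begin{align}\label{alt}
\text{either}\qquad E_{j+1}\leqslant\tfrac12E_j+e_k\qquad\text{or}\qquad\mu_{j+1}\leqslant\sigma\mu_j+e_k,
\end{align}
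where $e_k:=c(\gamma_k^2+\gamma_kM+\eps_k^2)\to0$.

Fix $N\in\mathbb N$, and suppose that the second alternative holds for exactly $d$ of the indices $0,\dots,N-1$. Iterating the estimates for $\mu_j$ and for $E_j$ separately, we find
\[
E_N\leqslant M^2\min\left\{\sigma^d,\ 2^{-N}(2\theta^{-n})^d\right\}+c(\data,N)\,e_k.
\]
Let $\beta\in(0,1)$ be defined by $\sigma^{1-\beta}(2\theta^{-n})^\beta=1$. The minimum is at most the geometric mean of its two entries with weights $1-\beta$ and $\beta$. This mean equals $2^{-\beta N}$, whatever the value of $d$. Letting $k\to\infty$, we conclude that
\[
\fint_{B_{r_N}(x_0)}\left|W-(W)_{B_{r_N}(x_0)}\right|^2dx\leqslant\theta^{2\alpha N}M^2,\qquad\text{where }\theta^{2\alpha}:=2^{-\beta}.
\]
This holds for all $N$ and all $x_0\in B_{1/2}$. Campanato's characterization of H\"older continuity and \eqref{lim} now give \eqref{mr}.

\textbf{Step 3: Level sets.} Let $W(x_0)\neq0$. After a rotation, $W(x_0)$ is a positive multiple of $e_n$. By \eqref{inv}, $D_nu$ is bounded below by a positive constant near $x_0$. Since $u$ is Lipschitz, the map $(x',x_n)\mapsto(x',u(x))$ is bi-Lipschitz near $x_0$. Write its inverse as $(x',y)\mapsto(x',\phi(x',y))$. Differentiating the identity $u(x',\phi(x',y))=y$ and using \eqref{inv}, we get
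\[
D_{x'}\phi(x',y)=-\frac{W'}{W_n}\big(x',\phi(x',y)\big)\qquad\text{for a.e. }(x',y).
\]
The right-hand side is of class $C^{0,\alpha}$ in $(x',y)$. Hence the identity holds in the classical sense for every $y$, and $\phi(\cdot,y)\in C^{1,\alpha}$. This proves the first assertion.

\textbf{Step 4: Continuous phases.} Let $y,y',m,m'$ range over bounded sets, and let $C$ depend on these sets and on $\Psi$. By \eqref{sa} and \eqref{grow}, $P_t\geqslant t^{p_+-1}/C$ for bounded $t$. Therefore, with $t':=T(y',m')$,
\[
|T(y,m)-t'|^{p_+}\leqslant C|m-P(y,t')|\leqslant C|m-m'|+C|P(y',t')-P(y,t')|.
\]
So $T$ is continuous, or locally H\"older continuous, whenever $P$ is. Since $T(y,m)\leqslant Cm^{1/p_+}$, the same is true of the map $(y,w)\mapsto T(y,|w|)w/|w|$, extended by zero at $w=0$. The second assertion follows from \eqref{inv}. \qed

\section{The transmission problem}\label{sec:8}

\begin{proof}[Proof of Theorem \ref{thm:pq}]
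The integrand of $\PP_{p,q}$ satisfies \eqref{sa} with $p_-=\min\{p,q,2\}$ and $p_+=L=\max\{p,q,2\}$. We have $P(y,t)=(p-1)t^p$ for $y>0$, and $P(y,t)=(q-1)t^q$ for $y\leqslant0$. Theorems \ref{thm:lip} and \ref{thm:mr} give the Lipschitz continuity of $u$ and the H\"older continuity of $W:=W_u$. By \eqref{inv},
\begin{align}\label{pm}
Du=\left(\frac{|W|}{p-1}\right)^{\frac1p}\frac W{|W|}\quad\text{in }\{u>0\},\qquad Du=\left(\frac{|W|}{q-1}\right)^{\frac1q}\frac W{|W|}\quad\text{in }\{u<0\}.
\end{align}
The right-hand sides, extended by zero where $W=0$, belong to $C^{0,\alpha/p}_{\loc}(\Omega)$ and $C^{0,\alpha/q}_{\loc}(\Omega)$, respectively.

Let $x_0\in\Gamma$. If $W(x_0)\neq0$, Step 3 of Section \ref{sec:7} shows that, near $x_0$, the function $u$ is strictly monotone in one direction and $\Gamma=\{u=0\}$ is a $C^{1,\alpha}$ graph. By \eqref{pm}, the one-sided limits of the gradient satisfy $(p-1)|Du^+|^p=|W|=(q-1)|Du^-|^q$ on this graph.

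If $W(x_0)=0$, then $|Du^+|^p+|Du^-|^q\leqslant C|x-x_0|^\alpha$ a.e.\ near $x_0$. Since $u(x_0)=0$, the stated growth of $u^\pm$ follows.
\end{proof}

\begin{rmk}
Estimate \eqref{mr} also classifies entire minimizers. Let $u$ be a local minimizer of $\PP$ in $\R^n$ with
\[
\liminf_{R\to\infty}R^{-\alpha}\fint_{B_R}\Psi(u,|Du|)\,dx=0.
\]
Then $W_u$ is constant. By \eqref{inv}, either $u$ is constant, or it is one of the functions of Remark \ref{rmk:opt} up to a rigid motion of $\R^n$. In particular, every non-constant Lipschitz entire minimizer of $\PP_{p,q}$ is a two-plane solution.
\end{rmk}

\end{document}
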